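\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\ms}[1]{\|#1\|}
\newcommand{\cL}{\mathcal L}

\title{Burr's conjecture for trees of class ratio below $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Burr conjectured in 1974 that a tree with bipartition classes of sizes $t_1\ge t_2\ge2$ has Ramsey number $\max\{t_1+2t_2,2t_1\}-1$. This is false for every fixed ratio $t_1/t_2>7/4$. We prove that for every $\lambda<4/3$ the formula is exact for all sufficiently large trees with $t_1\le\lambda t_2$, whatever their maximum degree. In particular, every large tree with two classes of size $t$ has Ramsey number $3t-1$.
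\end{abstract}

\section{Introduction}

The Ramsey number $R(T)$ of a tree $T$ is the least $N$ such that every red/blue colouring of the edges of $K_N$ contains a monochromatic copy of $T$. More than fifty years ago, Burr~\cite{Burr} proposed a formula for it.

\begin{conjecture}[Burr]\label{conj}
If $T$ is a tree with bipartition classes of sizes $t_1\ge t_2\ge 2$, then $R(T)=\max\{t_1+2t_2,2t_1\}-1$.
\end{conjecture}

The formula is always a lower bound. To see this, join two disjoint red cliques by blue edges, giving the cliques either $t_1+t_2-1$ and $t_2-1$ vertices, or $t_1-1$ vertices each.

Conjecture~\ref{conj} is true for paths~\cite{GG}, but Grossman, Harary and Klawe~\cite{GHK} showed that it is off by one for some double stars with $t_1\ge 3t_2$. Norin, Sun and Zhao~\cite{NSZ} found a linear error for double stars with $7/4<t_1/t_2<105/41$, and Das, Reed and Skokan~\cite{DRS} found trees with a linear error for every fixed ratio $t_1/t_2\ge2$.

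Two restrictions have been studied under which the formula might survive. The first is on the maximum degree. Improving an asymptotic result of Haxell, \L uczak and Tingley~\cite{HLT}, Montgomery, Pavez-Sign\'e and Yan~\cite{MPY} proved the formula when $\Delta(T)\le c|T|$, for a small constant $c$. The second is on the ratio $t_1/t_2$. For double stars the formula holds up to ratio $\sqrt2$ by~\cite{GHK}, and up to ratio $1.699$ by~\cite{NSZ}. For general trees the range $t_1\le 7t_2/4$ was left open, even if an additive constant is allowed; see~\cite[Section 1]{DRS}. To our knowledge, there was no ratio for which the exact formula was known for all large trees.

We settle Conjecture~\ref{conj} for large trees of any ratio below $4/3$.

\begin{theorem}\label{main}
For every $\lambda<4/3$ there is a $t_0$ such that every tree $T$ with bipartition classes of sizes $t_1,t_2$, where $t_0\le t_2\le t_1\le\lambda t_2$, satisfies
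$$R(T)=t_1+2t_2-1.$$
\end{theorem}

We do not decide the ratios from $4/3$ to $7/4$.

Our starting point is the method by which Reed and Stein~\cite{RS} proved the Erd\H os--S\'os conjecture in dense graphs. They put the cut vertices of the tree into two adjacent clusters and pack the remaining pieces fractionally. If the packing is blocked, then a stable set with a small neighbourhood is responsible, and they move some of the cut vertices into this set. We follow the same plan, but we obtain the stable set from linear programming duality in place of the Gallai--Edmonds theorem, and we use that it is a clique in the other colour. Related fractional packings appear in~\cite{DPRS}. As in~\cite{MPY}, colourings close to Burr's construction are treated separately. Section~\ref{sec:overview} describes the proof in more detail.

Theorem~\ref{main} also gives a bound for the remaining ratios, because we can add leaves to a tree until its ratio drops just below $4/3$.

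\begin{corollary}
Every tree $T$ with bipartition classes of sizes $t_1\ge t_2$ satisfies $R(T)\le\max\{t_1+2t_2-1,\ (5/2+o(1))t_1\}$ as $t_1\to\infty$.
\end{corollary}

For each fixed ratio below $4$, this improves on the bound $2|T|-2$ given by the Erd\H os--S\'os theorem~\cite{RS,RiS}.

\section{Overview of the proof}\label{sec:overview}

We argue by contradiction and measure sizes in units of $t_2$. The tree then has classes of sizes $\tau$ and $1$, and the host has size $\tau+2$. We cut the tree into small components at a few vertices, which will be embedded in copies of the two ends of an edge. These ends are the \emph{anchors}. We never construct the fractional packing of the components. By duality, it is enough to show that for every ordering of the host, the components can be mapped homomorphically so that no initial segment is overloaded (Lemma~\ref{embed}).

\medskip\noindent\textbf{Structure in the colouring (degrees and obstructions).}
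Colourings close to Burr's construction are handled by hand (Lemma~\ref{extremal}). In all other counterexamples, both colours appear between any two disjoint sets whose sizes are a little above $\tau$ and a little below $1$. Let $d$ be the largest degree that both ends of many edges have in the colour of the edge. Then $\delta=\tau+2-d$ behaves like a minimum degree in both colours. Anchors of degree $d$ fall short of the size of the tree by $\eta=\delta-1$.

\medskip\noindent\textbf{The embedding strategies.}
We distinguish two cases, according to how much of the tree is at odd distance from the roots of the components. We call these vertices far.

\textbf{Case 1 (many far vertices):} We take anchors of degree $d$ and make up the shortfall by sending far vertices out of their neighbourhoods. This can only fail because of a large stable set with a small neighbourhood. We then either move both anchors into the stable set and change colour (Claim~\ref{recolour}), or move one anchor into the set and the other into its neighbourhood (Claim~\ref{reanchor}).

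\textbf{Case 2 (few far vertices):} Now the tree resembles a double star, and we take anchors whose neighbourhoods together are larger than the tree. Their individual degrees may be small. To compensate, we show that for such trees both colours appear between considerably smaller sets (Claim~\ref{smallholes}).

\section{Preliminaries}

\subsection{Conventions}\label{sec:conv}

From now on, $T$ is a tree with bipartition classes $C$ and $D$, and $K$ is a red/blue complete graph on $|C|+2|D|-1$ vertices. Both belong to an infinite sequence along which $t:=|D|\to\infty$ and $|C|/t\to\tau\in[1,4/3)$. The \emph{mass} of a set $X$ is $\ms X:=|X|/t$. So $T$ and $K$ have masses
$$k:=\tau+1\qquad\text{and}\qquad n:=\tau+2.$$
We pass to subsequences freely, so that each bounded quantity under discussion converges. Relations between quantities normalised by $t$ are read in the limit: $x\le y$ means $x\le y+o(1)$, and $x<y$ means that $y-x$ is at least a positive constant. Relations between cardinalities are exact.

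A set of $o(t)$ vertices or of $o(t^2)$ edges is \emph{negligible}, and \emph{almost all} means all but a negligible set. \emph{Many edges} means at least $t^2/\log t$ edges. A pair $(X,Y)$ of possibly overlapping sets is \emph{blue} if the red edges with one end in $X$ and the other in $Y$ are negligible. Red pairs are defined likewise. Every statement below also holds with the colours exchanged.

\subsection{Regularity}

A pair $(W,W')$ of disjoint sets is \emph{$\eps$-regular} if for all $X\subseteq W$ and $X'\subseteq W'$ with $|X|\ge\eps|W|$ and $|X'|\ge\eps|W'|$, the density of $(X,X')$ is within $\eps$ of the density $p$ of $(W,W')$. For such an $X'$, all but at most $\eps|W|$ vertices of $W$ are \emph{typical} to $X'$, meaning that they have at least $(p-\eps)|X'|$ neighbours in it.

\begin{lemma}[Szemer\'edi~\cite{Sze}]
For every $\eps>0$ there is an $\ell_0$ such that every sufficiently large graph has $\ell$ disjoint \emph{clusters} of equal size, where $1/\eps\le\ell\le\ell_0$, which cover all but an $\eps$-fraction of the vertices, and such that all but at most $\eps\ell^2$ pairs of clusters are $\eps$-regular.
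\end{lemma}

Apply this to the red graph of $K$. The same pairs are then regular in blue. We let $\eps=\eps(t)$ tend to $0$ so slowly that each quantity below that is bounded in terms of $\eps$ alone is at most $\log\log t$. Let $m$ be the size of the clusters, and set $\rho:=\eps^{1/10}$.

We keep an edge of $K$ only if it lies in a regular pair in which its colour has density at least $\rho$, and each of its ends has at least $\rho m$ neighbours of that colour in the cluster of the other end. This discards $o(t^2)$ edges. After also deleting $o(t)$ vertices, we obtain a red/blue graph $G$ in which every vertex has $o(t)$ non-neighbours. Set $V:=V(G)$.

\subsection{Partitioning the tree}

We use a decomposition from~\cite{LKS}, in the form given in~\cite[Lemma 6]{RS}.

\begin{lemma}\label{cut}
For every $\alpha>0$ there is an $s_0$ such that every tree $T$ has a set $S$ of at most $s_0$ vertices with the following property. Each component of $T-S$ has at most $\alpha|T|$ vertices and at most two neighbours in $S$, and if it has two, then their distance is even and at least six.
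\end{lemma}

Choose $S$ so that the components have at most $\eps m$ vertices, and root each component at a neighbour of $S$. The \emph{near side} of a component is the bipartition class containing its root, and the other class is its \emph{far side}. The vertices of the near side other than the root are \emph{inner}. A component is \emph{trivial} if it is a single vertex, \emph{far} if its far side is strictly larger than its near side, and \emph{near} otherwise. Let $F_1$ and $F_2$ be the forests formed by the components rooted in $C$ and in $D$, respectively.

We group components of the same forest and the same type into \emph{packets} of at most $2\rho^2m$ vertices, so that all but at most six packets have at least $\rho^2m$ vertices. The terminology for components extends to packets.

\subsection{Embedding from two anchors}

Let $c_1c_2$ be an ordered edge of $G$, whose ends we call \emph{anchors}. A \emph{placement} assigns to each packet of $F_i$ a walk $c_iyzy'$ of $G$ in the colour of $c_1c_2$, where $y'=y$ is allowed. It \emph{sends} the roots of the packet to $y$, the far side to $z$, and the inner vertices to $y'$. A trivial packet only needs the edge $c_iy$. Different packets may use the same vertices.

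Given an ordering of $V$, the \emph{level} of the $j$th vertex is $j/t$. We will constantly use that the last vertex of a set $X$ has level at least $\ms X$. Whenever we send part of a packet to a vertex, we record a lower bound for the level of that vertex, and call it the \emph{target} of the part. The \emph{load} $M(\theta)$ is the mass of the vertices of $T-S$ whose target is at most $\theta$.

\begin{definition}
A placement is \emph{$\gamma$-safe} if $M(\theta)\le\theta-\gamma$ for every target $\theta$. We also allow levels and loads to be computed separately within up to three disjoint subsets of $V$, if together they contain all vertices to which something is sent. An ordered edge is \emph{$\gamma$-good} if it has a $\gamma$-safe placement for every ordering of $V$.
\end{definition}

We will need the following variant of the rounding argument of Beck and Fiala~\cite{BF}.

\begin{lemma}\label{round}
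Consider finitely many random vectors, each taking finitely many values, all nonnegative and of $\ell_1$-norm at most $b$. One can choose a value of each so that every coordinate of the sum exceeds its expectation by at most $2b$.
\end{lemma}

\begin{proof}
Regard the probabilities as variables, and call a variable floating if it lies in $(0,1)$. Call a coordinate active if its entries in the values with floating variables sum to more than $2b$. If $j>0$ variables are floating, then fewer than $j/2$ coordinates are active, and at most $j/2$ of the random vectors have a floating variable. So we can move the floating variables along a line, preserving total probabilities and the expectations of the active coordinates, until one of them stops floating. Repeat this. Once a coordinate is inactive, its expectation grows by at most $2b$.
\end{proof}

\begin{lemma}\label{embed}
Let $\gamma>0$ be constant. If many ordered edges of one colour are $\gamma$-good, then $K$ contains $T$ in that colour.
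\end{lemma}

\begin{proof}
We work in that colour. Set $\pi:=\lceil\rho^3m\rceil$ and $\gamma':=\gamma/8$. Let a nontrivial packet \emph{demand} from each of $y,z,y'$ the number of vertices it sends there, plus $\pi$. A trivial packet demands its size from $y$. The extra demands add up to $O(\rho t)=o(t)$.

Fix a good edge $c_1c_2$. Given weights $w\colon V\to[0,\infty)$, order $V$ by non-increasing weight and take a safe placement. For each $j$, the demand on the first $j$ vertices is at most $\max\{0,j-\gamma t/2\}\le(1-\gamma')j$. By partial summation, the $w$-weighted demand is at most $(1-\gamma')\sum_vw(v)$. (If levels are computed in separate subsets, we argue in each of them.) As $w$ was arbitrary, the separating hyperplane theorem gives a random placement in which the expected demand on every vertex is at most $1-\gamma'$.

Let $A_i$ be the neighbourhood of $c_i$ in $K$. For each cluster $W$, consider four coordinates: the total demand on $W$, and the numbers of roots sent to $W$ from $F_1$, from $F_2$, and from both. We apply Lemma~\ref{round} to the packets, with $b=7\rho^2m$. Recall that $|A_i\cap W|\ge\rho m$ if $W$ receives a root from $F_i$. So we obtain a placement in which the four coordinates are at most $1-\gamma'/2$ times
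\begin{equation}\label{profile}
|W|,\qquad |A_1\cap W|,\qquad |A_2\cap W|,\qquad |(A_1\cup A_2)\cap W|,
\end{equation}
respectively.

The \emph{profile} of $c_1c_2$ is the list of all numbers in~\eqref{profile}, rounded to multiples of $\eps m$. Both $|S|$ and the number of profiles are at most $\log\log t$. A graph on $O(t)$ vertices without $K_{s,s}$ has $O(st^{2-1/s})$ edges~\cite{KST}. Hence there is a $K_{|S|,|S|}$ whose edges, ordered from the first side to the second, are all good and have the same profile. Embed $S\cap D$ in the first side and $S\cap C$ in the second, and fix the placement found above for one of these edges.

Put each remaining vertex into a \emph{reservoir} independently with probability $\gamma'/4$. By Chernoff's bound, we may assume that the reservoir takes a $(\gamma'/4+o(1))$-fraction of each set in~\eqref{profile} of size at least $\rho m/2$, for every edge of our $K_{|S|,|S|}$. By Hall's theorem we can now embed all roots in their assigned clusters, outside the reservoir, each next to the image of its neighbour in $S$. Indeed, a set of roots assigned to $W$ is dealt with by the second, third or fourth number in~\eqref{profile}, according to which forests it meets. By the bound on the total demand, we can then give each nontrivial packet two private \emph{pools}, in the clusters of $z$ and $y'$, of the sizes it demands from these vertices. The pools avoid the reservoir and all vertices used so far.

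We embed the components of a nontrivial packet one at a time. If possible, take a component whose root is typical to the unused part of the far pool. Otherwise at most $\eps m$ components of the packet remain. We then take any one of them and move its root to a typical unused vertex of the reservoir, in the same cluster and still adjacent to its neighbour in $S$. The component may have a second vertex adjacent to $S$. By Lemma~\ref{cut} this is an inner vertex, and we embed it in the reservoir of the root's cluster, next to the image of its neighbour in $S$. All other vertices go into the pools.

Each of these sets has at least $\pi$ unused vertices when we start the component. We proceed from the root, making every image typical to the at most two sets meant for its children. There are at least $(\rho-\eps)\pi$ candidates, and at most $3\eps m$ of them are atypical or already used by the component, so this is possible. Finally, a cluster receives roots from at most $m/\pi$ nontrivial packets. So we use at most $\eps m/\rho^3+|S|=o(\rho m)$ vertices of its reservoir, and the reservoir is never exhausted.
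\end{proof}

\subsection{Colourings close to the extremal one}

This is the only place where the exact number of vertices of $K$ matters.

\begin{lemma}\label{extremal}
If $K$ has a set $U$ of mass $k$ such that $(U,U)$ is red and $(U,V(K)\setminus U)$ is blue, then $K$ contains a monochromatic copy of $T$.
\end{lemma}

\begin{proof}
Let $I$ be a largest set of vertices of $T$ that have degree at most two and pairwise distance at least three. Let $\gamma$ be the limit of $\ms I$. Set $\beta:=\gamma/100$ if $\gamma>0$, and $\beta:=1/100$ otherwise. Let $R$ be the set of vertices of $K$ with fewer than $\beta t$ blue neighbours in $U$, and let $B:=V(K)\setminus R$. Then $R$ differs from $U$ by a negligible set, so each vertex of $R$ has at most $2\beta t$ blue neighbours in $R$.

\smallskip
\emph{First assume $\gamma>0$.} Set $j:=|T|-|R|=o(t)$, so that $|B|=t-1+j$. We can split $T$ into $O(1)$ edge-disjoint subtrees with at most $t/10$ vertices each. One of them, $T_0$, contains the closed neighbourhoods of linearly many vertices of $I$. Root $T$ in $T_0$. Let $I_0$ consist of $\max\{j,0\}$ of these vertices, none of them the root, and set $I_1:=I\setminus I_0$.

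We try to embed $T-I_1$ in red, from the root downwards and starting with $T_0$, with $I_0$ going to $B$ and everything else to $R$. At least $|I_1|>2\beta t$ vertices of $R$ stay unused, so greedy steps within $R$ are always possible. When we reach the parent $u$ of a vertex $v\in I_0$, let $R^*$ be the set of vertices of $R$ available for $u$. If an unused vertex of $B$ has two red neighbours in $R^*$, we use it for $v$, and use these neighbours for $u$ and for the child of $v$, if there is one.

Suppose this always works. Each vertex of $I_1$ fits into all but at most $4\beta t$ of the unused vertices of $R$. The vertices of $I_1$ have disjoint neighbourhoods, so each unused vertex of $R$ can host all but at most $2\beta t$ of them. Hall's theorem completes a red copy of $T$.

So suppose it fails at some step. Then $|R^*|\ge|C|+0.8t$, and there are $t$ vertices of $B$ with at most one red neighbour in $R^*$ each. Keep the $|C|$ vertices of $R^*$ that send the fewest red edges to these $t$ vertices. The remaining red edges between the two sets form a matching of size at most $0.2t$. As $T$ has no $4$-cycle, we can greedily find as many disjoint non-adjacent pairs in $C\times D$. Map them onto this matching, and map the rest of $C$ and $D$ arbitrarily to the two sets. This is a blue copy of $T$.

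\smallskip
\emph{Now assume $\gamma=0$.} Leaves with different neighbours have distance at least three, so only $o(t)$ vertices of $T$ are adjacent to leaves. Hence the subtree $T'$ formed by the non-leaves has $o(t)$ leaves and $o(t)$ vertices of degree at least three. Deleting all these vertices from $T'$ leaves $o(t)$ paths whose vertices have degree two in $T$. Taking every third interior vertex of these paths gives a candidate for $I$. Thus $|T'|=o(t)$.

Let $R_0$ consist of almost all of $R$, such that its vertices have $o(t)$ blue neighbours in $R$ and $o(t)$ red neighbours in $B$. Let $B_0$ consist of almost all of $B$, such that its vertices have $o(t)$ red neighbours in $R$. Every vertex of $K$ has at least $|T|-1$ red or at least $t$ blue neighbours. If $t/2$ vertices of $R_0$ are of the first kind, we embed $T'$ greedily among them in red and then add the leaves greedily. So we may assume that there is a set $P\subseteq R_0$ of $t$ vertices of the second kind.

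Let $b(v)$ be the number of blue neighbours of $v$ in $R$. There are disjoint sets $Q,P'\subseteq P$ with $|Q|\ge t/200$ and $|P'|\ge t/2$ such that each $v\in P'$ has at most $b(v)/10$ blue neighbours in $Q$. To see this, put each vertex of $P$ into $Q$ with probability $1/100$ and use Markov's inequality. Set $h:=\max_{v\in P'}b(v)=o(t)$.

Root $T$ at a vertex of $C$ with the largest number $s$ of adjacent leaves, and map it to a vertex $v\in P'$ with $b(v)=h$. We embed $T'$ in blue from the root downwards. Vertices of $D$ go to $B_0$, vertices of $C$ with adjacent leaves go to $P'$, and the other vertices of $C$ go to $Q$. Directly after embedding a vertex of $C$, we put as many of its leaves as possible into $R$, stopping for good once the total number $e$ of leaves in $R$ reaches $h$. Each new image in $P'$ is chosen with at most $e/2$ blue neighbours among the images of these $e$ leaves and their parents. This excludes at most $8\beta t$ vertices, so the process can be completed.

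We claim that if $v\in P'$ is left with unembedded leaves, then $b(v)$ is at most the final value of $e$. This is clear if that value is $h$. Otherwise all $s$ leaves of the root went into $R$. Consider the moment at which $v$ was used, with the value $e\ge s$ just before, and let $r<s$ be the number of leaves that $v$ put into $R$. Then $v$ had no further unused blue neighbour in $R$. Moreover, $v$ has no blue edge to an earlier image in $P'$ that put no leaf into $R$, as $v$ was unused at that time. Hence $b(v)\le r+e/2+b(v)/10$, which gives $b(v)\le r+e$, as claimed.

With the final value of $e$, each such $v$ therefore has at least $t-e$ blue neighbours in $B$. Only $t-e$ vertices of $D$ have to go to $B$, so we can embed the remaining leaves of $D$ greedily. Finally, each vertex of $B_0$ has $|R|-o(t)\ge|C|+e$ blue neighbours in $R$, so we can also embed the leaves of $C$.
\end{proof}

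\section{The proof of Theorem~\ref{main}}

\subsection{Choosing a counterexample}

If Theorem~\ref{main} is false, then there is a sequence as in Section~\ref{sec:conv} in which $K$ has no monochromatic copy of $T$. By Lemma~\ref{embed}, we reach a contradiction whenever we find many $\gamma$-good edges of one colour, for a constant $\gamma>0$ and infinitely many $t$. We will omit $\gamma$ and speak of good edges and safe placements. In this section, neighbourhoods are taken in $G$, and the \emph{degree} of a vertex in a colour is the mass of its neighbourhood in that colour.

\subsection{Preparing $T$}

Let $p_i$ and $q_i$ be the total masses of the near and the far sides of $F_i$. The \emph{far mass} of a family of packets is the total mass of their far sides. Let $q^*$ be the far mass of the family of all far packets. We have
$$p_1+q_2=\tau\qquad\text{and}\qquad p_2+q_1=1.$$
We will also use the following two observations.
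\begin{enumerate}
\item[(T1)] The smaller sides of all packets have total mass at most $1$, and the larger sides have total mass at least $\tau$.
\item[(T2)] A near packet has at most as many roots as far vertices, and a far packet has at most half as many.
\end{enumerate}
Packets have size $o(t)$. So a random choice shows that for $\alpha\in[0,1]$, every family of packets has an \emph{$\alpha$-fraction}: a subfamily with $\alpha$ times its mass of roots, of far vertices and of inner vertices, for each type of packet and each forest.

\subsection{Preparing $G$}

Let $d$ be the largest number such that, for some colour, many edges of that colour have both ends of degree at least $d$ in that colour. Set
$$\delta:=n-d\qquad\text{and}\qquad\eta:=\delta-1=k-d.$$

\begin{claim}\label{degrees}
Let $\theta\le\delta$.
\begin{enumerate}
\item[(a)] We have $d\ge n/2$, and so $\eta\le\tau/2$.
\item[(b)] The vertices of red degree less than $\theta$ have mass at most $\theta$. Almost all vertices of a red-stable set have red degree at least $\delta$.
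\item[(c)] In every ordering of $V$, almost all vertices of level at least $\theta$ have a red neighbour of level at least $\theta$.
\end{enumerate}
\end{claim}

\begin{proof}
For (a), we may assume that the set $X$ of vertices of red degree at least $n/2$ has mass at least $n/2$. We are done unless $(X,X)$ is blue. But then $\ms X=n/2$ and $(X,V\setminus X)$ is red, and again we are done.

Vertices of red degree less than $\delta$ have blue degree greater than $d$, so they span a negligible set of blue edges. This gives (b). The exceptions in (c) form a red-stable set, and each has fewer than $\theta t$ red neighbours. So (c) follows in the same way, after decreasing $\theta$ by $o(1)$.
\end{proof}

Whenever we use (c), we tacitly remove the negligible set of exceptions before choosing vertices. Next, we exclude large monochromatic pairs.

\begin{claim}\label{extend}
If $(X,Y)$ is a blue pair with $\ms X>\tau$, $\ms Y\ge1$ and $\ms{X\cup Y}\ge k$, then the pair $(X\setminus Y,\,V\setminus(X\cup Y))$ is red.
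\end{claim}

\begin{proof}
Otherwise, for some constant $\beta>0$, there is a blue bipartite graph $J$ of minimum degree at least $\beta$ with sides $X'\subseteq X\setminus Y$ and $E\subseteq V\setminus(X\cup Y)$. We may assume that $\ms{X'}\le1$. For a small constant $\gamma\le\beta/4$, choose a set $X_1$ of mass $\tau+\gamma$ with $X'\subseteq X_1\subseteq X$, using as little of $Y$ as possible. Then $Y_1:=Y\setminus X_1$ has mass at least $1-\gamma$. After deleting negligible sets, each vertex of $X_1$ is blue-adjacent to almost all of $Y_1$, and vice versa.

We show that every blue edge $c_1c_2$ with $c_1\in Y_1$ and $c_2\in X'$ is good, computing levels separately in $X_1$, $Y_1$ and $E$. For a $\beta/2$-fraction of the packets, let $y$ be the last blue neighbour of $c_1$ in $X'$ or the last $J$-neighbour of $c_2$, as appropriate. Send the near side to $y$, and the far side to the last $J$-neighbour of $y$. This puts mass $\tau\beta/2$ into $X_1$ and mass $\beta/2$ into $E$, both with target $\beta$. For all other packets, send the vertices of $C$ to $X_1$ with target $\tau+\gamma$, and those of $D$ to $Y_1$ with target $1-\gamma$. The total loads in $X_1$ and $Y_1$ are $\tau$ and $1-\beta/2$, so the placement is safe.
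\end{proof}

\begin{claim}\label{nohole}
\begin{enumerate}
\item[(a)] There is no blue pair of disjoint sets $X,Y$ with $\ms X>\tau$ and $\ms Y\ge1$.
\item[(b)] There is no red-stable set $Z$ whose red neighbourhood $Y$ satisfies $\ms Y\le1$ and $\ms Z\ge\max\{1,1+\ms Y-\delta\}$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose $(X,Y)$ is as in (a). Applying Claim~\ref{extend} after removing a small random part of $X$, we see that $(X,X)$ is red. Also $\ms Y=1$, as otherwise we could remove a small part of $Y$ and contradict Claim~\ref{extend}. Together with Claim~\ref{extend} for $(X,Y)$ itself, this shows that $(V\setminus Y,X)$ is red. Applying Claim~\ref{extend} to this red pair, we find that $(V\setminus Y,Y)$ is blue. So, as above, $(V\setminus Y,V\setminus Y)$ is red. Now Lemma~\ref{extremal} gives a contradiction.

Suppose $Z$ is as in (b), and set $U:=V\setminus Y$. Then $(U,Z)$ is blue. Let $Z'\subseteq Z$ have mass $1$. By (a) for $(U\setminus Z',Z')$, we have $\ms Y=1$. By Claim~\ref{extend}, the pair $(U\setminus Z',Y)$ is red. If $\ms Z>1$, then finitely many choices of $Z'$ show that $(U,Y)$ is red. If $\ms Z=1$, then $\delta\ge1$, so $(Z,Y)$ is red by Claim~\ref{degrees}(b), and again $(U,Y)$ is red. This contradicts (a).
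\end{proof}

\subsection{Choosing the constants}

We regard $\tau,\eta,q_1,q_2,q^*$ as real numbers, namely as their limits, and choose constants
$$0<\sigma\ll\mu\ll\xi.$$
Here $\xi$ is small compared to the margin in each of the finitely many strict inequalities between these numbers that occur below. By Claim~\ref{nohole} and a diagonal argument, we can choose $\mu$ so that the following hold for all large $t$.
\begin{enumerate}
\item[(G1)] Between disjoint sets of masses at least $\tau+\xi$ and $1-\mu$, each colour has at least $\mu t^2$ edges.
\item[(G2)] If $Z$ is stable in one colour, $Y$ is its neighbourhood in that colour, and $\ms Z\ge\max\{1,1+\ms Y-\delta\}-\mu$, then $\ms Y\ge1+\mu$.
\end{enumerate}

\subsection{Stable set obstructions}

A \emph{$g$-obstruction} is a set $Z$ that is stable in one colour, whose neighbourhood in that colour has mass $1+g$, and which satisfies
$$g\ge\max\{\mu,\eta\}\qquad\text{and}\qquad\ms Z\ge1+g-\eta-2\sigma.$$
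Only an obstruction can prevent us from sending a far side to a high level.

\begin{claim}\label{lift}
Fix a colour and an ordering of $V$. Let $s\ge-\sigma$ and $0<f\le\min\{s,1\}+2\sigma$. Let $L$ consist of almost all vertices of level at least $k-s$, and let $\ms A\ge n/2-\sigma$.
\begin{enumerate}
\item[(a)] If $\ms{A\cap L}\le\sigma$, then there is an edge $yz$ such that $y\in A$ has level at least $f$ and $z\in L$.
\item[(b)] If $\ms A\ge d$ and there is no such edge, then there is a $g$-obstruction with $g\le\min\{\eta+f,\tau-s\}$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $A_0$ be the set of vertices of $A$ of level at least $f$, and note that $\ms L=1+s$. In (a) we have $s\le k-\ms A+\sigma$, and so
$$\ms{A_0\setminus L}\ge\ms A-s-3\sigma\ge2\ms A-k-4\sigma\ge1-6\sigma.$$
The masses of $A_0\setminus L$ and $L$ add up to at least $n/2+1-4\sigma$. As $\tau<4/3$, the larger one is at least $1+\tau/4-2\sigma\ge\tau+\xi$. So (G1) provides the edge.

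In (b), the set $Z:=A_0\cap L$ equals $A_0$ or $A\cap L$, up to a negligible set. So it is not negligible, by (a) and since $f<d$. Its neighbourhood, of mass $1+g$ say, avoids $A_0\cup L$. Hence $Z$ is stable, and
$$1+g\le\delta+f,\qquad 1+g\le k-s,\qquad 1+g\le\delta+f-(1+s)+\ms Z.$$
These give the upper bounds on $g$ and the lower bound on $\ms Z$. Claim~\ref{degrees}(b) gives $g\ge\eta$, and then (G2) gives $g\ge\mu$.
\end{proof}

We will fill the highest levels as follows. A \emph{stack} is a list of packets, each with a designated \emph{high side}. The \emph{position} $x$ of a packet is the mass of the high sides preceding it, and the \emph{height} $b$ of the stack is the mass of all high sides. The packet is \emph{lifted} if its high side, or a side at least as large, has target at least
$$h(x):=k+\sigma^2-x.$$
If all packets of the stack are lifted and $\theta\ge h(b)$, then mass at least $k+\sigma^2-\theta$ has target above $\theta$. Therefore
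\begin{equation}\label{stack}
M(\theta)\le\theta-\sigma^2\qquad\text{for all }\theta\ge h(b),
\end{equation}
and only smaller targets have to be checked. To lift a far side, we use Claim~\ref{lift} with $s=x-\sigma^2$.

For a family $\cL$ of nontrivial packets, let $\Lambda(\cL)$ be the mass of the near sides of $\cL$ plus the mass of the smaller sides of all other packets. If $\cL$ contains only far packets, then $\Lambda(\cL)\le1$ by (T1).

The next two claims turn an obstruction into a copy of $T$.

\begin{claim}\label{recolour}
Let $\eta\le\tau/4$ and $g\le\tau/2+\sigma$. There is no $g$-obstruction if
\begin{enumerate}
\item[(i)] $g\le q^*-\sigma^2$, or
\item[(ii)] $\eta>0$, and some family $\cL$ of nontrivial packets contains all far packets, has far mass $g+\sigma^2$, and satisfies $\Lambda(\cL)<\delta$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose $Z$ is a red $g$-obstruction, and let $U\supseteq Z$ be the complement of its red neighbourhood. Then $\ms U=k-g\ge n/2-\sigma>\delta$, and all edges of $G$ from $Z$ to $U$ are blue. We work in blue and show that every edge inside $Z$ is good. Fix one, and delete from $U$ and $Z$ the negligible set of vertices that are not adjacent to both anchors.

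Any packet can be placed \emph{at} a vertex $u\in U$: we send its larger side to $u$, and its smaller side to the last neighbour of $u$ in $Z$, with target $\ms Z$. If $\eta>0$ and $u$ has level at least $\delta$, we use $Z$ only for the roots of far packets. The rest of the smaller side then goes to a neighbour of $u$ given by Claim~\ref{degrees}(c), with target $\delta$.

In case (i), let $\cL$ be a family of far packets of far mass $g+\sigma^2$. In both cases, stack $\cL$ with the far sides as high sides. Place each packet outside $\cL$ at a vertex of $U$ of level at least $k-g$. Place the packet of $\cL$ in position $x$ at a vertex of $U$ of level at least $h(x)$, if there is one. Otherwise, take an edge $yz$ from Claim~\ref{lift}(a) with $A=U$ and $f=x+\sigma$, and send the near side to $y$ and the far side to $z$. If $\eta>0$, send the inner vertices to a neighbour of $z$ with target $\delta$ instead.

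By~\eqref{stack}, it remains to consider targets $\theta<k-g$. The vertices sent to some $y$ contribute at most $\theta-\sigma$ to $M(\theta)$, because in each packet they are at most as numerous as the far vertices. If $\eta\le0$, the only other target is $\ms Z>1$, and the load is at most $1$ by (T1). If $\eta>0$, the other targets are $\ms Z\ge1-2\sigma$ and $\delta$. Then only roots have targets below $\delta$. These roots all lie in far packets or all lie in $\cL$, so their mass is at most $\max\{k/3,g+\sigma^2\}\le7/9$. For $\theta\ge\delta$ we have $M(\theta)\le\Lambda(\cL)<\delta$. So the placement is safe.
\end{proof}

\begin{claim}\label{reanchor}
If $\eta>\tau-1$, then there is no $g$-obstruction with $g\le2\eta-\sigma$.
\end{claim}

\begin{proof}
Suppose $Z$ is a red $g$-obstruction with neighbourhood $Y$. Set $e:=g-\eta$, so that $\ms Y=\delta+e$, where $\delta>\tau$. By Claim~\ref{degrees}(b), we may assume that each vertex of $Z$ has red degree at least $\delta$ into $Y$, and hence blue degree at most $e$ into $Y$. So $e\ge\mu$ by (G1), and $\ms Z>1$. We work in red. The average degree from $Y$ into $Z$ is at least
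$$\frac{(1+e-2\sigma)\delta}{\delta+e}=1+\frac{e\eta-2\sigma\delta}{\delta+e}>1.$$
Thus there are many edges $c_1c_2$ such that $c_1\in Z$, and $c_2\in Y$ has degree greater than $1$ into $Z$. We show that they are good, computing levels separately in $Y$ and $Z$.

Send the near sides of $F_2$ to the last neighbour of $c_2$ in $Z$, and the far sides to the last neighbour of that vertex. Send the trivial packets of $F_1$ to the last neighbour of $c_1$. For the other packets of $F_1$, send the far side to the last vertex $z$ of $Z$, the inner vertices to the last neighbour of $z$, and the roots to the last common neighbour of $c_1$ and $z$.

All vertices of $D$ go to $Z$ with targets greater than $1$, and all vertices of $C$ go to $Y$. The roots of the nontrivial packets of $F_1$ have mass at most $q_1\le1$ and target $\delta-e\ge1+\sigma$. The rest of $C$ has target $\delta>\tau$. So the placement is safe.
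\end{proof}

\subsection{The embedding, Case 1: many far vertices}

For $\eta\ge0$, set
$$(\kappa_1,\kappa_2):=\begin{cases}(0,0)&\text{if }\eta=0,\\ (1/2,\,3\eta/2)&\text{if }0<\eta\le\tau-1,\\ (\eta,\eta)&\text{if }\eta>\tau-1.\end{cases}$$
Note that $\kappa_2\le\kappa_1\le\tau/2$. In Case 1 we assume that $\eta<0$, or that $q_i>\kappa_i$ for some $i$.

Say that many red edges $c_1c_2$ have both ends of red degree at least $d$. We show that they are good. Fix one of them and an ordering of $V$, work in red, and let $A_i$ be the neighbourhood of $c_i$. By Claim~\ref{degrees}(c), every packet has a \emph{standard} placement, in which its near side has target $d$ and its far side has target $\delta$.

\subsubsection{Case 1.1: $\eta\le0$}

We stack all packets, with the larger sides as high sides. An initial segment comes first, then the trivial and near packets, and then the remaining far packets. If $q^*>0$, the initial segment consists of far packets of far mass $2\sigma^2$. If $q^*=0$ and $\eta<0$, it is empty.

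If $q^*=\eta=0$, then $q_1+q_2>0$. In this case the initial segment is a fraction of the near packets with far mass $2\sigma^2$ and total mass at most $\sigma/2$. We call these packets \emph{special}, and designate their far sides as high. A special packet of $F_i$ can be lifted so that its other side has target at least $\sigma$. Indeed, if $A_i$ has a vertex of level at least $h(x)$, we send the near side there and use Claim~\ref{degrees}(c). Otherwise we use Claim~\ref{lift}(a) with $f=\sigma$.

Replace each position exceeding $\tau$ by $\tau$. We will place each non-special packet so that its larger side has target $h(x)$ and its smaller side has target
$$f:=\min\{x,1\}+\sigma.$$
By (T1), the sides that are not lifted then contribute at most $(\theta-\sigma)+\sigma/2$ to the load at any target $\theta$. Together with~\eqref{stack}, for the stack cut off at height $\tau$, this shows that the placement is safe.

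Consider a trivial or near packet of $F_i$. We have $h(x)\le d$, because $\eta<0$ or $x\ge2\sigma^2$. So if $f\le\delta$, the standard placement will do. Otherwise, let $Z$ be the set of vertices of $A_i$ of level at least $\max\{h(x),f\}$. Then
$$\ms Z\ge d-h(x)-\sigma\ge1+f-\delta-3\sigma.$$
If no vertex of $Z$ had a neighbour of level at least $f$, then $Z$ would be stable with a neighbourhood of mass at most $f\le1+\sigma$, contrary to (G2). So we can place the packet.

Now consider a far packet. If we cannot place it, Claim~\ref{lift}(b) gives a $g$-obstruction with
$$\mu\le g\le\min\{x+\sigma,\ \tau-x+\sigma^2\}\le\tau/2+\sigma.$$
In particular, the packet is not in the initial segment, and $x<\tau-\sigma$. By (T1), the latter implies that $q^*>0$ and $x\ge2\sigma^2+\tau-q^*$. Hence $g\le q^*-\sigma^2$, contrary to Claim~\ref{recolour}(i).

\subsubsection{Case 1.2: $\eta>0$}

We first show that for each $b\le\max\{q^*,\kappa_2+3\sigma\}$ there is a family $\cL_b$ of far mass $b$ with
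\begin{equation}\label{Lambda}
\Lambda(\cL_b)<\delta,
\end{equation}
which either consists of far packets or contains all far packets.

This is clear if $b\le q^*$. Otherwise, choose $i$ with $q_i>\kappa_i$. Take all far packets and an $\alpha$-fraction of the near packets of $F_i$, for a suitable $\alpha\le b/q_i<1$. If $i=2$, each packet contributes at most its vertices in $D$ to $\Lambda(\cL_b)$, so $\Lambda(\cL_b)\le1$. If $i=1$, then by (T1),
$$\Lambda(\cL_b)\le(1-\alpha)+\alpha(p_1+q_2)=1+\alpha(\tau-1).$$
This is less than $\delta$ if $\eta>\tau-1$. It is also less than $\delta$ if $\eta\le\tau-1$, since then $\alpha\le3\eta+6\sigma$ and $\tau-1<1/3$. This proves~\eqref{Lambda}.

Set $b:=q^*$ if $q^*>2\eta$, and $b:=\eta+\sigma^2$ otherwise. Then $h(b)\le d$. Stack $\cL_b$, with the far sides as high sides and with the far packets first. Use the standard placement for the packets outside $\cL_b$, and for those with $h(x)\le\delta$. We lift each remaining packet of $F_i$ as follows.
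\begin{itemize}
\item For a far packet, we look for an edge as in Claim~\ref{lift}, with $A=A_i$ and $f=x/2+\sigma$. The roots get target $f$, the far side gets $h(x)$, and the inner vertices get $\delta$.
\item For a near packet, if $A_i$ has a vertex of level at least $h(x)$, we send the near side there and give the far side target $\delta$. Otherwise we proceed as for a far packet, but with $f=x+\sigma$. Here the edge exists by Claim~\ref{lift}(a).
\end{itemize}

Suppose all these edges exist. Only roots have targets $\theta<\delta$, and for such targets (T2) gives $M(\theta)\le\theta-\sigma$. For $\delta\le\theta<h(b)$, the load is at most the mass of the near sides of $\cL_b$ plus that of the far sides of all other packets. If $\cL_b$ contains all far packets, this is $\Lambda(\cL_b)<\delta$. Otherwise, it is at most $1+(q^*-b)\le\delta-\sigma^2$. By~\eqref{stack}, the placement is safe.

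So suppose the edge does not exist for a far packet in position $x\le b$. Then Claim~\ref{lift}(b) gives a $g$-obstruction with $g\le\eta+x/2+\sigma$ and $g\le\tau-x+\sigma^2$. Thus
$$g\le\eta+b/2+\sigma\qquad\text{and}\qquad g\le(2\eta+\tau)/3+\sigma.$$
If $\eta>\tau/4$, then $\eta>\tau-1$ and $g\le2\eta-\sigma$, contrary to Claim~\ref{reanchor}. Hence $\eta\le\tau/4$ and $g\le\tau/2+\sigma$. If $q^*>2\eta$, then $g\le q^*-\sigma^2$, contrary to Claim~\ref{recolour}(i). Hence $g\le3\eta/2+2\sigma$, and Claim~\ref{reanchor} shows that $\eta\le\tau-1$. But now $g+\sigma^2\le\kappa_2+3\sigma$, and the family $\cL_{g+\sigma^2}$ contradicts Claim~\ref{recolour}. This finishes Case 1.

\subsection{The embedding, Case 2: few far vertices}

We now assume that $\eta\ge0$, $q_1\le\kappa_1$ and $q_2\le\kappa_2$. We begin by finding the anchors. The counting follows the ideas used for double stars in~\cite{GHK}.

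\begin{claim}\label{wide}
There is a constant $a\ge\max\{1+\tau/4+\xi,\ (n-\delta)/\delta-\xi\}$ such that, in some colour, there are many edges $c_1c_2$ whose ends have neighbourhoods $A_1,A_2$ with
$$\ms{A_1}\ge a,\qquad\ms{A_2}\ge1+\sigma,\qquad\ms{A_1\cup A_2}\ge k+\sigma.$$
\end{claim}

\begin{proof}
Let $\Delta$ be the largest number such that at least $t/\sqrt{\log t}$ vertices have degree at least $\Delta$ in one colour. Then $\Delta\ge d$. Set
$$\delta_0:=\max\{1,n-\Delta\}\le\delta,\qquad a_0:=\max\{\delta_0,(n-\delta_0)/\delta_0\},\qquad a:=a_0-\xi.$$
We have $a_0(a_0+1)\ge n>(1+\tau/4)(2+\tau/4)$, so $a$ is as large as claimed. Also $a_0\le\min\{k,\Delta\}$. Call an edge \emph{wide} if it is as in the claim, and suppose that neither colour has many wide edges.

Let $R$ be the set of vertices of red degree at least $k-\sigma$, and define $B$ in the same way for blue. Let $c\in R$ have red neighbourhood $A$, and set $O:=V\setminus A$. Consider the vertices $u\in A$ for which the red neighbourhoods of $c$ and $u$ together have mass at most $k+\sigma$. If there are any, then $\ms O\ge1-\sigma$, and each has red degree at most $2\sigma$ into $O$. By (G1) they have mass at most $\tau+\xi$. For any other $u\in A$, either $u\in B$ or $cu$ is wide.

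So almost every vertex of $R$ has red degree at least $1-2\xi$ into $B$. Likewise, almost every vertex of $B$ has blue degree at least $1-2\xi$ into $R$. If $R\cup B$ is not negligible, then neither set is, and $\ms R\ms B\ge(1-2\xi)(\ms R+\ms B)$. This gives $\ms R+\ms B\ge4-8\xi>n$, which is impossible. Therefore almost all vertices have degree at least $\max\{1+\sigma,\delta_0\}$ in both colours.

Say that $t/\sqrt{\log t}$ vertices have red degree at least $\Delta$. One of them, $c$, lies in only $o(t)$ wide edges. Define $A$ and $O$ as before, so that $\ms O\le\delta_0$. For almost every $u\in A$, the red neighbourhoods of $c$ and $u$ together have mass at most $k+\sigma$, and so $u$ has blue degree at least $1-\sigma$ into $O$. By (G1), this forces $\ms O\ge1+\sigma$. By averaging, linearly many $v\in O$ have blue degree at least $\ms A/\ms O-\xi$ into $A$. Almost all of them are blue neighbours of $c$ of blue degree at least $a$. For these $v$, the blue neighbourhoods of $v$ and $c$ together have mass at least
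$$\ms O+\frac n{\ms O}-1-\xi\ge2\sqrt n-1-\xi>k+\sigma,$$
as $n<4$. So $vc$ is wide, contrary to the choice of $c$.
\end{proof}

Because $q_2$ is small, we can improve on (G1).

\begin{claim}\label{smallholes}
Let $\eta>0$ and $1/3+\xi\le x\le1-\xi$. Then $G$ has edges of both colours between any two disjoint sets $X$ and $L$ with $\ms X=x$ and $\ms L=k-x+\sigma$.
\end{claim}

\begin{proof}
Suppose there is no red edge between $X$ and $L$, and work in blue. Set $\theta:=\min\{\delta,2-x\}-\sigma$. Since $q_2\le\min\{3\eta/2,2/3\}$, we have
\begin{equation}\label{theta}
1+(1-x+\sigma)q_2<\theta.
\end{equation}
By Claim~\ref{degrees}(b), linearly many vertices of $L$ have degree at least $\theta$. We show that $c_1c_2$ is good whenever $c_2$ is such a vertex and $c_1\in X$ is a neighbour of $c_2$. Given an ordering, one of $X$, $L$ contains linearly many vertices of level at least $k+\sigma/2$.

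If $X$ does, we send $D$ to $X$ with target $k+\sigma/2$, and $C$ to $L$ with target $\ms L>\tau$. This is safe.

If $L$ does, let $u\in L$ be a neighbour of $c_1$ of level at least $k+\sigma/2$. Send the near sides of $F_1$ to $u$, and give its far sides target $\theta$ by Claim~\ref{degrees}(c). For an $(x-\sigma)$-fraction of $F_2$, send the far sides to $u$, and the near sides to the last common neighbour of $c_2$ and $u$ in $X$. For the rest of $F_2$, the degree of $c_2$ and Claim~\ref{degrees}(c) give both sides target $\theta$. The load at $x$ is at most $x-\sigma$, and the load at $\theta$ is the left-hand side of~\eqref{theta}. So this placement is safe, too.
\end{proof}

We show that the edges from Claim~\ref{wide} are good. Fix one of them and an ordering of $V$. Set $a_1:=a$, $a_2:=1+\sigma$ and $\delta':=\min\{\delta,4/3\}$. One of the sets $A_j$ contains linearly many vertices of level at least $k+\sigma/2$. We give the near sides of $F_j$ target $k+\sigma/2$ and its far sides target $\delta'$. It remains to place the other forest $F_i$, and to check the loads at the targets below $k+\sigma/2$.

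If $\eta=0$, all far sides are negligible. Then it suffices to give the near sides of $F_i$ target $a_i>p_i$, and the far sides target $1$. So assume $\eta>0$. The definition of $\kappa_1$ and $\kappa_2$ gives
\begin{equation}\label{qs}
q_1,q_2\le\tau/2<2/3,\qquad q_1+q_2\le\tau,\qquad q_1+q_2<\delta'.
\end{equation}
For each $x\in[1/3+\xi,1-\xi]$, at least one of the following \emph{$x$-placements} is available for all packets of $F_i$.
\begin{enumerate}
\item[(P1)] Near sides have target $1+x-2\sigma$, and far sides have target $\delta'$.
\item[(P2)] Trivial packets have target $a_i$. In all other packets, the roots have target $a_i-x$, the far side has target $1+x-2\sigma$, and the inner vertices have target $\delta'$.
\end{enumerate}
Indeed, let $L$ be the set of vertices of level at least $1+x-2\sigma$, without the exceptions of Claim~\ref{degrees}(c). If $A_i$ meets $L$, we get (P1). Otherwise, Claim~\ref{smallholes} gives an edge between $L$ and the last $xt$ vertices of $A_i$, and we get (P2).

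\subsubsection{Case 2.1: $i=2$}

We use a $2/3$-placement for one half of $F_2$, and a $(1/3+\xi)$-placement for the other half. In each half, the side that does not get target $1+x-2\sigma$ has mass at most $\max\{p_2,q_2\}/2$. Counting also the far sides of $F_1$, and lowering some targets slightly, we obtain the following bounds.
$$\begin{array}{l|cccccc}
\text{target}&\frac13&\frac23-\xi&1+\sigma&\delta'&\frac43&\frac53-2\sigma\\[2pt]\hline
\text{load}&\frac{q_2}2&q_2&1&\max\{1,q_1+q_2\}&\max\{1+\frac{q_2}2,q_1+q_2\}&1+q_2
\end{array}$$
By~\eqref{qs}, the placement is safe.

\subsubsection{Case 2.2: $i=1$ and $\eta>\tau-1$}

We use a $(1-\xi)$-placement for one half of $F_1$, and a $2/3$-placement for the other half. Since $a\ge1+\tau/4+\xi$ and $q_1+q_2\le\tau$, the same count gives the following bounds.
$$\begin{array}{l|ccccc}
\text{target}&\frac\tau4+\xi&\frac13+\frac\tau4&\min\{1+\frac\tau4,\delta'\}&\frac53-2\sigma&2-2\xi\\[2pt]\hline
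\text{load}&\frac{q_1}2&q_1&\tau&\tau+\frac{q_1}2&\tau+q_1
\end{array}$$
The placement is safe, because $q_1\le\tau/2$ and $\tau<\min\{\delta,4/3\}$.

\subsubsection{Case 2.3: $i=1$ and $0<\eta\le\tau-1$}

Here $\delta'=\delta$, $q_1\le1/2$, $q_1+q_2\le1$ and $a\ge2/\tau-\xi>3/2$. Set $x:=1-\xi$. If (P1) is available, we use it for all of $F_1$. The loads are then at most $1$ at $\delta$ and $\tau+1/2$ at $2-2\xi$, which is safe.

Otherwise we use (P2) for a $2\eta$-fraction of $F_1$. In the rest of $F_1$, the near sides get target $a$ and the far sides get target $\delta$. The load at $\delta$ is at most $2\eta\tau+(1-2\eta)(q_1+q_2)$, and so we have the following bounds.
$$\begin{array}{l|cccc}
\text{target}&\frac12&\delta&\min\{a,2-2\xi\}&2-2\xi\\[2pt]\hline
\text{load}&\eta&1+2\eta(\tau-1)&\tau+\frac12-\eta&\tau+\frac12
\end{array}$$
(If $a\ge2-2\xi$, the last column replaces the third.) Only the comparison with $a$ needs an argument. We have $a\ge(k-\eta)/(1+\eta)-\xi$, and the inequality $\tau+\frac12-\eta<(k-\eta)/(1+\eta)$ is equivalent to $\eta(\tau+\frac12-\eta)<\frac12$. The left-hand side of the latter is increasing for $\eta\le\tau-1$, so it is at most $\frac32(\tau-1)<\frac12$. Hence the placement is safe.

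In every case we have found many good edges of one colour. By Lemma~\ref{embed}, $K$ contains a monochromatic copy of $T$, and this contradiction proves Theorem~\ref{main}.\qed

\end{document}
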